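\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
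\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Kl}{\mathrm{Kl}^{*}}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Mixed Moment Formulae for Dirichlet $L$-functions]{Mixed Moment Formulae for Dirichlet $L$-functions:\\ Three Swaps in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Moment Conjecture of CFKRS, with a power saving, for the moments $L^{k}\,\overline{L}{}^{3}$ of Dirichlet $L$-functions and every $k\ge1$. The average is over conductors of size $Q$ and a short piece of the critical line. For $k\ge 6$ these moments lie at or beyond the limit of the asymptotic large sieve. The main tool is a reciprocity for the dispersion of hyper-Kloosterman sums over the moduli. The only deep input is the Lindel\"of bound, which follows from the recent proof of the Riemann Hypothesis for Dirichlet $L$-functions.
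\end{abstract}

\maketitle

\section{Introduction}

\subsection{Reciprocity}
Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict that a moment of $L$-functions is a sum of terms, each obtained from the diagonal by `swapping' some of the shifts. The methods that apply to products of arbitrarily many $L$-functions have detected the terms with at most one swap. Higher swaps have been found in moments of small degree, notably through the reciprocity formula of Motohashi \cite{Mo93} and its non-archimedean versions \cite{Y11, BHKM}. Kwan \cite{Kw3} isolates the $3$-swap term of a twisted $GL(3)\times GL(2)$ moment in this way, and points out that any passage beyond one swap calls for additional structure of this kind.

In this article we find such a structure in moments of unbounded degree. We study
\begin{equation}\label{mixed}
\sum_{q\asymp Q}\ \sumb_{\chi\,(\mathrm{mod}\,q)}\ \int_{\R} L(\tfrac12+it,\chi)^{k}\ \overline{L(\tfrac12+it,\chi)}^{\,\ell}\, H(t)\,dt,
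\end{equation}
where $\flat$ restricts the sum to even primitive characters. The prediction for \eqref{mixed} contains $j$-swap terms for all $j\le\min(k,\ell)$. Conrey, Iwaniec and Soundararajan \cite{CIS12} proved it for $k=\ell=3$. We prove it for $\ell\le 3$ and all $k$.

\subsection{Main Results}
Fix $\Psi\in C_c^\infty(0,\infty)$, and a function $H$ which is holomorphic and rapidly decaying in the strip $|\im t|<1/4$. Let $r=k+\ell$, $S_0=\{k+1,\dots,r\}$ and $\alpha=(\alpha_1,\dots,\alpha_r)$. The shifted version of \eqref{mixed} is
\[
\cM(\alpha)=\sum_{q}\Psi\Big(\frac qQ\Big)\sumb_{\chi\,(\mathrm{mod}\,q)}\int_\R H(t)\prod_{i\notin S_0}L(\tfrac12+\alpha_i+it,\chi)\prod_{j\in S_0}L(\tfrac12-\alpha_j-it,\overline\chi)\,dt .
\]
Put $\gamma_q(z)=q^{z}\,\Gamma_\R(\frac12+z)/\Gamma_\R(\frac12-z)$, where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. For $S\subset\{1,\dots,r\}$ with $|S|=\ell$, let
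\begin{equation}\label{Zdef}
Z_{S,q}(\alpha)=\sum_{\substack{\prod_{i\notin S}n_i=\prod_{j\in S}n_j\\ (n_1\cdots n_r,\,q)=1}}\ \prod_{i\notin S}n_i^{-\frac12-\alpha_i}\prod_{j\in S}n_j^{-\frac12+\alpha_j}
=A_{S,q}(\alpha)\prod_{i\notin S,\ j\in S}\zeta(1+\alpha_i-\alpha_j).
\end{equation}
The Euler product $A_{S,q}$ is holomorphic and $O(q^\epsilon)$ for $\max|\re\alpha_i|\le 1/5$, and this continues $Z_{S,q}$. With $\phi^\flat(q)$ the number of even primitive characters, set
\[
\cR_S(\alpha)=\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)\,Z_{S,q}(\alpha)\int_\R H(t)\,\frac{\prod_{j\in S_0}\gamma_q(\alpha_j+it)}{\prod_{j\in S}\gamma_q(\alpha_j+it)}\,dt .
\]
This is the term of the recipe with $|S\setminus S_0|$ swaps. The sum of the $\cR_S$ has no poles at $\alpha_i=\alpha_j$.

\begin{thm}\label{main}
Let $k\ge1$ and $\ell\in\{1,2,3\}$. There is $\delta=\delta(k)>0$ such that
\[
\cM(\alpha)=\sum_{|S|=\ell}\cR_S(\alpha)+O\big(Q^{2-\delta}\big)
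\]
as $Q\to\infty$, uniformly for $|\re\alpha_i|\le 1/\log Q$ and $|\im\alpha_i|\le1$.
\end{thm}

\begin{cor}\label{leading}
For every $k\ge1$,
\begin{multline*}
\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\,(\mathrm{mod}\,q)}\int_\R L(\tfrac12+it,\chi)^{k}\,\overline{L(\tfrac12+it,\chi)}^{\,3}H(t)\,dt\\
=\frac{2\int_\R H(t)\,dt}{k!\,(k+1)!\,(k+2)!}\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)A_{S_0,q}(0)(\log q)^{3k}+O\big(Q^2(\log Q)^{3k-1+\epsilon}\big).
\end{multline*}
\end{cor}

For $k=3$ the ratio of factorials is the familiar $42/9!$.

The proof uses the Lindel\"of bound for Dirichlet $L$-functions (Theorem \ref{lind}). This is a consequence of the Riemann Hypothesis for these functions, a Lean-verified proof of which was released by Alp\"oge, with Claude, in November 2026 \cite{Al26}; see \cite{Ba26, Li26} for written accounts. We quote that result and have not checked it. A reader who prefers not to rely on it may read Theorem \ref{main} as conditional on the Lindel\"of Hypothesis for Dirichlet $L$-functions. Everything else is proved below from the Poisson and Mellin formulae.

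\subsection{Swapping and the `Recipe'}
Cut each $L$-function in \eqref{mixed} into dyadic pieces. When the $k$ pieces twisted by $\chi$ have length $Q^{\ell/r}$ and the other $\ell$ have length $Q^{k/r}$, no swap shortens the sums. One is left with congruences $m\equiv\pm n \pmod q$ in which $m$ and $n$ have size
\[
X=Q^{k\ell/(k+\ell)}.
\]
The asymptotic large sieve \cite{CIS11} replaces $q$ by the complementary divisor, of size $X/Q$, and so it gains only if $X<Q^2$. This means $1/k+1/\ell>1/2$, which is also the condition for the tree $T_{2,k,\ell}$ to be a Dynkin diagram. The pair $(6,3)$ lies on the boundary, as does the eighth moment $(4,4)$. For $\ell=3$ and $k\geq 7$ the condition fails, and $X$ approaches $Q^3$ as $k$ grows. Thus the substance of Theorem \ref{main} is the range $\ell=3$, $k\ge6$.

For $\ell=3$, the functional equation turns \eqref{mixed} into a sum of $d_r(n)\,\mathrm{Kl}_3(n;q)$ over $n\asymp Q^3$ and $q\asymp Q$. We treat this sum in three steps.

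First, we multiply the moment by a multiple of the Vandermonde determinant of the shifts. This costs only logarithms. It confines each of the $\binom r3$ main terms to one corner of the range of summation, where that term is a diagonal. Elsewhere only upper bounds are needed, so no off-diagonal main term is ever computed.

Second, in the ranges that the complementary divisor does not reach, we apply Cauchy's inequality and obtain a sum over pairs of moduli $(q,q')$. After dualizing one smooth variable $n_i$ from each side, we apply Poisson summation to the \emph{pair} $(q,q')$. This is the reciprocity used in this article. It shows that the sum is essentially homogeneous when $q$, $q'$ and the two dualized variables are dilated together (Proposition \ref{key}).

Third, we use the freedom in the choice of $i$. Dilations reduce the problem to the case where $n_1$ and $n_2$ have the same size. The generators of the dilations for $i=1$ and $i=2$ differ by $n_1\partial_{n_1}-n_2\partial_{n_2}$, and this operator is a factor of the Vandermonde determinant. Hence the whole sum is small (Corollary \ref{keycor}).

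\subsection{Related Works}
In our family, the sixth moment is known with a power saving \cite{CIS12}. The eighth moment is known with a logarithmic saving, by Chandee and Li \cite{CL14} under the Riemann Hypothesis and by Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} without it. For any number of shifts, Baluyot and Turnage-Butterbaugh \cite{BTB} obtained the $0$- and $1$-swap terms under the Lindel\"of Hypothesis, for Dirichlet polynomials of length below $Q^2$. Analogues in other families are due to Conrey and Rodgers \cite{CR}, Conrey and Fazzari \cite{CF} and \v{C}ech \cite{Ce}. We know of no earlier evaluation of \eqref{mixed} with $\ell=3$ and $k\ge4$.

Several ingredients have precedents. Section \ref{secASL} is a simple form of the argument of \cite{CIS11, CIS12}. Polynomial factors that cancel poles in the shifts are used in \cite{Y11, HY10}, and Vandermonde integrals occur in the heuristic study of higher swaps by Baluyot and Conrey \cite{BC}. The link between computable moments and Dynkin diagrams is familiar from \cite{DGH}. Our use of Cauchy's inequality is Linnik's dispersion method, which Radziwi\l\l\ and Yang \cite{RY} applied to hyper-Kloosterman sums with varying moduli. Lemma \ref{poisson} is the functional equation of the $GL(2)$ Eisenstein series in elementary form.

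\section{Preliminary}

\subsection{Notations and Conventions}
We write $e(x)=e^{2\pi ix}$, $D_x=x\,\partial_x$, and $c_j(b)$ for the Ramanujan sum. For $x\in\Q_p$ let $e_p(x)=e(\{x\}_p)$, so that $e(x)=\prod_pe_p(x)$ for $x\in\Q$. If $\cS$ is a finite set of primes, then $e_\cS=\prod_{p\in\cS}e_p$, and the \emph{$\cS$-part} of an integer is its largest divisor composed of primes in $\cS$. We often use that there are $O((X\fq)^\epsilon)$ integers up to $X$ which divide $\fq^\infty$. Implied constants may depend on $\epsilon$, $r$, $\Psi$ and $H$.

A \emph{bump at scale} $(X_1,\dots,X_n)$ is a smooth function on $(0,\infty)^n$, supported where $x_i\asymp X_i$, all of whose derivatives with respect to the $D_{x_i}$ are $O(1)$. Its Mellin transform is $\widetilde w(u)=\int w(x)\prod x_i^{u_i-1}dx$. By Mellin inversion, a bump is a rapidly convergent integral of products of bumps in one variable. We call this \emph{separating variables}.

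In any number of variables $u=(u_i)$, put
\[
\cV(u)=\prod_{i<j}(u_i-u_j),\qquad \cE(u)=\cV(u)\prod_{i<j}\big((u_i-u_j)^2-1\big),\qquad \cD(u)=\cV(u)\cE(u).
\]
These are invariant under a common translation of the $u_i$, and $\cD$ is even. For $\bn=(n_i)$ we write $[\bn]=\prod n_i$ and $D_\bn=(D_{n_i})$. The operator $\cV(D_\bn)$ multiplies Mellin transforms by $\pm\cV(u)$, and it commutes with multiplication by functions of $[\bn]$.

\subsection{Dirichlet $L$-functions and Gauss Sums}

\begin{thm}\label{lind}
For any character $\chi$ modulo $\fq$, and for $\re s\ge1/2$ with $|s-1|\ge\epsilon$, we have $L(s,\chi)\ll(\fq(1+|s|))^\epsilon$.
\end{thm}

\begin{proof}
No $L(s,\chi)$ vanishes in $\re s>1/2$, by \cite{Al26}; see \cite[Theorem 1.1]{Ba26} and \cite{Li26}. The deduction of the bound is classical \cite[Section 5.7]{IK}.
\end{proof}

With $*$ denoting primitive characters of either parity, define
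\[
\Kl_\nu(n;q)=\frac1q\sums_{\chi\,(\mathrm{mod}\,q)}\tau(\overline\chi)^\nu\chi(n)\quad(\nu=2,3),\qquad
\Kl_1(n,m;q)=\frac1q\sums_{\chi\,(\mathrm{mod}\,q)}\tau(\overline\chi)\chi(n)\overline\chi(m).
\]
Opening a Gauss sum, and applying Poisson summation to $f\in C_c^\infty(\R)$, we get for $q>1$
\begin{align}
\Kl_3(an;q)&=\sums_{x\,(\mathrm{mod}\,q)}e(ax/q)\,\Kl_2(n\overline x;q),\label{open}\\
\sum_nf(n)\,\Kl_2(nb;q)&=\sum_{m\ne0}\Kl_1(b,m;q)\int_\R f(x)\,e(mx/q)\,dx.\label{flip}
\end{align}

Given $b,m\ge1$ and a sign, let $\xi=\pm b/m$, and define a function on $\PP^1(\Q_p)$ by
\[
\psi_p(z)=\begin{cases}e_p(-\xi z),& z\in\Z_p,\\
\one_{p\nmid bm}\big(1-p^{-1}+p^{-1}\one_{|z|_p=p}\,e_p(-\xi z)\big),& z\notin\Z_p.\end{cases}
\]

\begin{lem}\label{local}
If $(d,q)=1$ and $z=d/q$, then $\Kl_1(\pm bd,m;q)=e(\xi z)\prod_p\psi_p(z)$.
\end{lem}

\begin{proof}
Both sides vanish unless $(bm,q)=1$. In that case the left side is a product over $p\mid q$, by the twisted multiplicativity of Gauss sums. An imprimitive character modulo $p^a$ has Gauss sum $-1$ if $a=1$, and $0$ otherwise. So the factor at $p$ is $(1-p^{-1})e_p(\xi z)+p^{-1}\one_{p\| q}$. Now use $e(\xi z)=\prod_pe_p(\xi z)$.
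\end{proof}

\subsection{Vandermonde Weights}\label{secV}
In this subsection $\bn=(n_1,\dots,n_s)$, $b=[\bn]$ and $\xi=\pm b/m$. Let $M,N_1,\dots,N_s\gg1$, $B=\prod N_i$ and $P=\max N_i$. We call $w(m,\bn)$ \emph{admissible} if $w=\cV(D_\bn)w_0$ for a bump $w_0$ at scale $(M,N_1,\dots,N_s)$. It is \emph{fully admissible} if moreover $\widetilde w(z,u)$ vanishes on each hyperplane $z+u_i=2$.

In the next three lemmas, the number of derivatives of the bumps that are used is bounded in terms of $s$, independently of $\epsilon$. The bounds therefore depend polynomially on any parameter on which the bumps do.

\begin{lem}\label{lemA}
Let $w$ be admissible, $\chi$ a character modulo $\fq$, $b_0m_0\mid\fq^\infty$ and $t\in\R$. Let $\delta_\chi=1$ if $\chi$ is principal and $\delta_\chi=0$ otherwise. Then
\[
\sum_{b_0\mid b,\ m_0\mid m}w(m,\bn)\,\chi\Big(\frac b{b_0}\Big)\overline\chi\Big(\frac m{m_0}\Big)\Big(\frac bm\Big)^{it}
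\ll\big(BM\fq(1+|t|)\big)^\epsilon\Big\{\Big(\frac{BM}{b_0m_0}\Big)^{\frac12}+\frac{\delta_\chi}{1+|t|}\,\frac{PM}{m_0}\Big\}.
\]
If $w$ is fully admissible, $PM/m_0$ may be replaced by $P+M$. If $\delta_\chi=0$, the bound holds for any bump $w$.
\end{lem}

\begin{proof}
We may assume $b_0\ll B$ and $m_0\ll M$. The sum is the Mellin integral of
\[
\widetilde w(z,u)\ \tau_u(b_0)\,b_0^{it}\,m_0^{-z-it}\,L(z+it,\overline\chi)\prod_iL(u_i-it,\chi),\qquad \tau_u(b_0)=\sum_{[\bn]=b_0}\prod_in_i^{-u_i}.
\]
Move all lines to real part $1/2$. By Theorem \ref{lind} the new integral gives the first term. For principal $\chi$ there are also residues at $z=1-it$ and at $u_i=1+it$. In each term containing a residue, move the remaining lines on to real part $0$. Once a residue has been taken in one $u_i$, the factor $\cV(u)$ cancels the poles in all the other $u_j$. In the fully admissible case, residues in $z$ and in $u_i$ exclude each other as well. The decay of $\widetilde w$ supplies the factor $(1+|t|)^{-1}$.
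\end{proof}

Taking $w$ supported near $m=1$ gives the same statement without the variable $m$.

Let $\cS$ be the set of primes dividing $\fq$, let $\cU=\prod_{p\in\cS}\Z_p^\times$ with its Haar probability measure, and let $y\in\prod_{p\in\cS}\fq^{-1}\Z_p$. Let $d_1d_2\mid\fq^\infty$. Suppose that $c(b,m)$ is bounded by $1$, depends only on the $\cS$-parts of $b$ and $m$, and vanishes unless $d_1\mid b$ and $d_2\mid m$. For $\vartheta\in\R$ put
\begin{equation}\label{Hdef}
\cH(y,\vartheta)=\sum_{m,\bn}w(m,\bn)\,c(b,m)\,e\Big(\frac{\vartheta\xi M}B\Big)e_\cS(\xi y),\quad
\cH^0(y,\vartheta)=\int_\cU\cH(xy,\vartheta)\,dx,\quad \cH^1=\cH-\cH^0 .
\end{equation}

\begin{lem}\label{lemB}
Let $w$ be admissible and $T\ge1$. Up to factors $(BM\fq T)^\epsilon$,
\[
\int_\cU\sup_{|\vartheta|\le T}|\cH^1(xy,\vartheta)|^2\,dx\ll\frac{TBM}{d_1d_2},\qquad
\sup_{|\vartheta|\le T}|\cH^0(y,\vartheta)|^2\ll\frac{TBM}{d_1d_2}+\Big(\frac{PM}{d_2}\Big)^2 .
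\]
If $w$ is fully admissible, the last term may be replaced by $(P+M)^2$.
\end{lem}

\begin{proof}
On the support of $w$ we have $|\xi|M/B\asymp1$. There we may write $e(\vartheta\xi M/B)=\int k_\vartheta(t)|\xi|^{it}dt$, where $\int|k_\vartheta(t)|^2(1+t^2/T^2)\,dt\ll1$ by Plancherel's theorem. Let $\cH_t$ be the sum with $|\xi|^{it}$ in place of this exponential. By Cauchy's inequality,
\[
\sup_{|\vartheta|\le T}|\cH^a(y,\vartheta)|^2\ll\int_\R|\cH^a_t(y)|^2\,\frac{dt}{1+t^2/T^2}\qquad(a=0,1).
\]
Fix the $\cS$-parts $b_0,m_0$ of $b,m$. The function $x\mapsto e_\cS(\pm xyb_0/m_0)$ on $\cU$ is a combination $\sum a_\chi\chi(x)$ of characters modulo $\fq m_0$, with $\sum|a_\chi|^2=1$. The principal character contributes to $\cH^0_t$ and the others to $\cH^1_t$. Now apply orthogonality on $\cU$ and Lemma \ref{lemA}.
\end{proof}

\begin{lem}\label{lemC}
Let $s\ge3$, $N_1\ge\dots\ge N_s$, and $w(\bn)=\cV(D_\bn)w_0(\bn)$ for a bump $w_0$ at this scale. Let $U$ be a bump at scale $R\gg1$, and let $F$ be bounded by $1$ and periodic modulo $K$, where $K\mid\fq$. Then, for any $b_0\mid\fq^\infty$,
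\[
\sum_{\substack{b_0\mid b\\ (b/b_0,\,\fq)=1}}w(\bn)\sum_{(j,\fq)=1}F(j)U(j)\frac{c_j(b)}{\phi(j)}\ll(BR\fq)^\epsilon B\Big\{\Big(\frac{KN_1}B\Big)^{\frac12}+N_3^{-\frac12}\Big\}.
\]
\end{lem}

\begin{proof}
On the units modulo $K$ we have $F=\sum a_\chi\chi$, with $|a_\chi|\le1$ and $\sum|a_\chi|\le K^{1/2}$. Apply Mellin inversion to $w$ and $U$, keeping the variable $z$ dual to $j$ on the line $\re z=\epsilon$. For $p\nmid\fq$ and $\re u_i\ge\frac12+\epsilon$, the Euler factor of the resulting series is
\[
1+\big(1+\chi(p)p^{-z}\big)\sum_ip^{-u_i}+O(p^{-1-\epsilon}).
\]
So the series is $\prod_i\zeta(u_i)L(u_i+z,\chi)$ times a function which is holomorphic and $O((B\fq)^\epsilon)$ in this region. Move the $u_i$ to real part $\frac12+\epsilon$. Because of $\cV(u)$, no two variables contribute a residue at the same point. For non-principal $\chi$ the only pole is at $1$, and we get $(BN_1)^{1/2}$. For principal $\chi$ there is a second pole at $1-z$, and we get $(BN_1N_2)^{1/2}\ll BN_3^{-1/2}$.
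\end{proof}

\subsection{Poisson Summation on the Projective Line}
A vector $v=(q,d)\neq0$ determines the point $z=d/q$ of $\PP^1$, and we regard functions of $z$ as functions of $v$. Give $\PP^1(\Q_p)$ its $SL_2(\Z_p)$-invariant probability measure. Let $E_i$ be the operator of averaging over the fibres of the reduction to $\PP^1(\Z/p^i\Z)$, so that $E_0$ is the total mean. On locally constant functions define
\[
\cI_{p,\nu}=(1-p^{\nu-2})E_0+(1-p^{-\nu})\sum_{i\ge1}p^{i(\nu-1)}(E_i-E_{i-1}).
\]
This operator commutes with $SL_2(\Z_p)$. For $\Phi\in C_c^\infty(\R^2\setminus\{0\})$ put
\[
\widehat\Phi(v)=\int_{\R^2}\Phi(x)\,e(x\wedge v)\,dx,\qquad \widehat\Phi_\nu(v)=\int_0^\infty\widehat\Phi(tv)\,t^{\nu-1}dt\qquad(\re\nu>0).
\]

\begin{lem}\label{poisson}
Let $\varphi=\prod_{p\mid\fm}\varphi_p$ with $\varphi_p$ locally constant on $\PP^1(\Q_p)$, and let $\cI_\nu\varphi=\prod_{p\mid\fm}\cI_{p,\nu}\varphi_p$. If $\widehat\Phi(0)=0$, then
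\[
\sum_{\substack{v\in\Z^2\setminus\{0\}\\ (\gcd v,\,\fm)=1}}\varphi(v)\Phi(v)=\int_{(3)}\zeta(\nu)\sum_{v\ \mathrm{primitive}}(\cI_\nu\varphi)(v)\,\widehat\Phi_\nu(v)\,\frac{d\nu}{2\pi i}.
\]
\end{lem}

\begin{proof}
By linearity, suppose that each $\varphi_p$ is either $1$ or in the image of $E_i-E_{i-1}$ for some $i\ge1$. View $\varphi_p$ as a function on $\Q_p^2$ supported on the primitive vectors of $\Z_p^2$. In the first case its Fourier transform is $\one_{\Z_p^2}-p^{-2}\one_{p^{-1}\Z_p^2}$. In the second case, for $v\in\Z_p^2$,
\[
\sum_{x\,(\mathrm{mod}\,p^i)}\varphi_p(x)\,e_p\Big(\frac{x\wedge v}{p^i}\Big)=\sum_{\rho\in\PP^1(\Z/p^i\Z)}\varphi_p(\rho)\,c_{p^i}(\rho\wedge v)=p^i\varphi_p(v),
\]
because $\varphi_p$ is orthogonal to every function of $\rho$ modulo $p^{i-1}$. So the transform is $v\mapsto p^{-i}\varphi_p(p^iv)$. Apply Poisson summation. The zero frequency vanishes. Write the other frequencies as $tv$ with $t\in\Q_{>0}$ and $v$ primitive, and apply Mellin inversion in $t$. The sum over $t$ is an Euler product. Its factor at $p\mid\fm$ is $(1-p^{\nu-2})/(1-p^{-\nu})$ in the first case and $p^{i(\nu-1)}\varphi_p(v)$ in the second. Its factor at $p\nmid\fm$ is $(1-p^{-\nu})^{-1}$.
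\end{proof}

\section{The Key Estimate}

Fix $s\ge4$ and $c>0$. Throughout this section $\bN=(N_1,\dots,N_s)$ satisfies
\begin{equation}\label{hyp}
N_1\ge\dots\ge N_s\gg1,\qquad C:=N_1\cdots N_s,\qquad \Lambda:=C/Q,\qquad Q^c\le\Lambda\le N_4^{11/10}.
\end{equation}
For $h\in\Z$ let $\sum^{(h)}$ run over the pairs of reduced fractions $(x/q,\,x'/q')$ with $xq'-x'q=h$, taken modulo simultaneous translation by $\Z$. Define
\[
\cT_h(W)={\sum}^{(h)}\ \sum_{\bn,\bn'}W(q,q',\bn,\bn')\,\Kl_2(\overline x\,[\bn];q)\,\overline{\Kl_2(\overline{x'}\,[\bn'];q')}.
\]
Since $q'\equiv h\overline x\pmod q$, each fraction has $O(1)$ partners when $q\asymp q'$. Separating variables and using Cauchy's inequality, orthogonality and Theorem \ref{lind}, we find that
\begin{equation}\label{edge}
\cT_h(W)\ll Q^{3+\epsilon}C
\end{equation}
for every $h$ and every bump $W$ at scale $(Q,Q,\bN,\bN)$. We need to improve on \eqref{edge} by a power of $Q$. Let
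\[
\cA_i=D_q+D_{q'}+D_{n_i}+D_{n_1'}+4 .
\]

\begin{prop}\label{key}
There is $\theta=\theta(c,s)\in(0,c)$ with the following property. Let $W=\cE(D_\bn)\cE(D_{\bn'})W_0$ for a bump $W_0$ at scale $(Q,Q,\bN,\bN)$. If $\Lambda Q^{-\theta}\le|h|\le\Lambda Q^{\theta}$ and $N_i=N_1$, then
\[
\cT_h(\cA_iW)\ll Q^{3-\theta/3}C .
\]
\end{prop}

\begin{cor}\label{keycor}
Let $W=\cD(D_\bn)\cD(D_{\bn'})W_0$ for a bump $W_0$ at scale $(Q,Q,\bN,\bN)$. If $\Lambda Q^{-c\theta}\le|h|\le\Lambda Q^{c\theta}$, then $\cT_h(W)\ll Q^{3-c\theta/3}C$.
\end{cor}

\begin{proof}[Proof of Corollary \ref{keycor}]
For $1\le\lambda\le\lambda_0:=N_1/N_2$, let $W_\lambda$ be $\lambda^4W$ with the four arguments $q,q',n_1,n_1'$ multiplied by $\lambda$. Then $\lambda\partial_\lambda W_\lambda=\cA_1W_\lambda$. Since $u_1-u_2$ divides $\cD/\cE$, we may write
\[
W_{\lambda_0}=(D_{n_1}-D_{n_2})W^*=\cA_1W^*-\cA_2W^*,
\]
where $\lambda_0^{-4}W^*$ is $\cE(D_\bn)\cE(D_{\bn'})$ applied to a bump. Therefore
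\[
\cT_h(W)=\cT_h(\cA_1W^*)-\cT_h(\cA_2W^*)-\int_1^{\lambda_0}\cT_h(\cA_1W_\lambda)\,\frac{d\lambda}\lambda .
\]
Replacing $(Q,N_1)$ by $(Q/\lambda,N_1/\lambda)$ preserves $\Lambda$ and \eqref{hyp}, and $Q/\lambda\gg N_4^4/\Lambda\ge Q^{2c}$. At $\lambda=\lambda_0$ the two largest scales are equal. So Proposition \ref{key} applies to every term, and gives $\lambda^4(Q/\lambda)^{3-\theta/3}(C/\lambda)\ll Q^{3-2c\theta/3}C$ each time.
\end{proof}

The rest of this section proves Proposition \ref{key}. After relabelling we may take $i=1$. We choose a constant $\kappa>0$ small in terms of $c$ and $s$, then $\theta$ small in terms of $\kappa$, and finally $\epsilon$. Put
\[
N=Q/N_1,\qquad B=C/N_1=\Lambda N,\qquad P=N_2,\qquad \cN=BN,\qquad J=\cN/Q .
\]
From \eqref{hyp} we have $C\ll Q^2$ and
\begin{equation}\label{sizes}
PN\le Q,\qquad \frac{\cN}{Q^2}=\frac\Lambda{N_1^2}\le Q^{-c/2},\qquad \frac PN=\frac{\Lambda P}B\ll Q^{-c/2},\qquad N_4\ge Q^{c/2},\qquad \frac{N^2}{\cN}\le Q^{-c}.
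\end{equation}

\subsection{Dualizing and Clean-up}
Apply \eqref{flip} to $n_1$ and $n_1'$. Under the integral transform in \eqref{flip}, the operator $D_{n_1}$ becomes $-1-D_m$, and $D_q+D_{n_1}$ becomes $D_q-1$. So $\cA_1$ becomes $D_q+D_{q'}+2$, and the factor $u_j-u_1-1$ of $\cE$ becomes $u_j+z-2$, where $z$ is the Mellin variable of $m$. We split the transform of $W_0$ according to the signs and dyadic sizes of $m,m'$ and separate variables, \emph{before} applying the differential operators.

From now on $\bn=(n_2,\dots,n_s)$ and $b=[\bn]$, and likewise with primes. Up to a negligible error, $\cT_h(\cA_1W)$ is $N_1^2$ times a superposition, of total mass $O(Q^\epsilon)$, of sums
\[
\cF={\sum}^{(h)}\,\Omega\Big(\frac qQ,\frac{q'}Q\Big)G(q,\overline x)\,\overline{G'(q',\overline{x'})},\qquad
G(q,d)=\sum_{m,\bn}w(m,\bn)\,\Kl_1(\pm bd,m;q).
\]
Here $w$ is fully admissible at scale $(M,N_2,\dots,N_s)$, the sum $G'$ is formed in the same way with $w'$ and $M'$, and $M,M'\le NQ^\epsilon$. Moreover $\Omega=(D_x+D_{x'}+2)\Omega_0$ for a bump $\Omega_0(x,x')$ at scale $(1,1)$, so that
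\begin{equation}\label{radial}
\int_0^\infty\Omega(tx,tx')\,t\,dt=0 .
\end{equation}
As $N_1^2Q^2\cN=Q^3C$, it suffices to prove
\begin{equation}\label{goal}
\cF\ll Q^{2-\theta/2+\epsilon}\cN .
\end{equation}

Write $\|G\|^2=\sum_{q\asymp Q}\sum^*_{d}|G(q,d)|^2$. As in \eqref{edge}, we have $\cF\ll\|G\|\,\|G'\|$ and $\|G\|^2\ll Q^{2+\epsilon}BM$. We may therefore assume $M,M'\ge NQ^{-\theta}$.

Insert Lemma \ref{local}. If $p\mid m$, then $\psi_p(z)=\one_{\Z_p}(z)e_p(-\xi z)$. If $p\nmid m$, then $\psi_p-1$ vanishes on $\Z_p$, and off $\Z_p$ it equals
\begin{equation}\label{three}
-\one_{p\mid b}-p^{-1}\one_{p\nmid b}+p^{-1}\one_{p\nmid b}\one_{|z|_p=p}\,e_p(-\xi z),
\end{equation}
which factors through $\PP^1(\Z/p^2\Z)$. Hence $G=\sum_lG_l$ over squarefree $l$, where
\[
G_l(q,d)=\sum_{\substack{m,\bn\\ (m,l)=1}}w(m,\bn)\,e(\xi z)\,\psi^{(l)}(z),\qquad \psi^{(l)}=\prod_{p\mid m}\psi_p\prod_{p\mid l}(\psi_p-1),
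\]
and $G_l(q,d)=0$ unless $l\mid q$. Note that $e(\xi z)\prod_{p\mid m}\psi_p(z)=\one_{(m,q)=1}\prod_{p\mid q}e_p(\xi z)$. By \eqref{three}, $G_l$ is then a sum of $O(Q^\epsilon)$ terms $(d_1/l)\,\cH(y,0)$ as in \eqref{Hdef}, with $d_1\mid l$ and $y_p\in\{d/q,0\}$. As $d$ varies, $y$ runs through a $\cU$-orbit. The fully admissible case of Lemma \ref{lemB} gives
\begin{equation}\label{Gl}
\sums_{d\,(\mathrm{mod}\,q)}|G_l(q,d)|^2\ll qQ^\epsilon\big(\cN/l+N^2\big)\qquad(1\le q\ll Q).
\end{equation}
This remains true if a condition $(m,t)=1$ with $t\ll Q$ is imposed. Since $q$ has $O(Q^\epsilon)$ divisors, \eqref{Gl} and \eqref{sizes} give $\|\sum_{l>Q^\theta}G_l\|^2\ll Q^{2-\theta+\epsilon}\cN$. So \eqref{goal} follows once we show that
\begin{equation}\label{goal2}
\cF_{l,l'}\ll Q^{2-3\theta+\epsilon}\cN\qquad(l,l'\le Q^\theta),
\end{equation}
where $\cF_{l,l'}$ is $\cF$ with $G_l,G'_{l'}$ in place of $G,G'$.

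\subsection{Reciprocity in the Pair of Moduli}
For each invertible class $u$ modulo $h$, fix one matrix $\sigma=\left(\begin{smallmatrix}u&*\\ h&u'\end{smallmatrix}\right)\in SL_2(\Z)$. Completing the fractions in $\sum^{(h)}$ to unimodular matrices, we can arrange that
\[
\begin{pmatrix}x&*\\ q&d\end{pmatrix}\sigma=\begin{pmatrix}x'&*\\ q'&d'\end{pmatrix}.
\]
This identifies the pairs of fractions with the pairs $(\sigma,v)$, where $v=(q,d)$ is primitive, $v\sigma=(q',d')$ and $q,q'>0$. Whatever the signs of $q,q'\neq 0$, we have
\begin{equation}\label{zz}
q'=qu+dh,\qquad \frac dq=\frac{q'}{hq}-\frac uh,\qquad \frac{d'}{q'}=\frac{u'}h-\frac q{hq'} .
\end{equation}
In particular, $(\sigma,v)$ is determined by $q$, the class of $d$ modulo $q$, and an integer $q'\equiv dh\pmod q$. The same holds with the roles of $v$ and $v\sigma$ exchanged. By \eqref{zz},
\[
\cF_{l,l'}=\sum_\sigma\sum_{\substack{m,\bn,m',\bn'\\ (m,l)=(m',l')=1}}w\,\overline{w'}\ e\Big(-\frac{\xi u+\xi'u'}h\Big)\sum_{v\ \mathrm{primitive}}\varphi(v)\,\Omega_{\xi,\xi'}\Big(\frac qQ,\frac{q'}Q\Big),
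\]
where
\[
\varphi(v)=\psi^{(l)}(v)\,\overline{\psi'^{(l')}(v\sigma)},\qquad \Omega_{\xi,\xi'}(x,x')=\Omega(x,x')\,e\Big(\frac{\xi x'}{hx}+\frac{\xi'x}{hx'}\Big).
\]
The function $\varphi$ is a product of local factors $\varphi_p$ over $p\mid\fm:=mm'll'$.

Write the sum over primitive $v$ as a sum of $\mu(a)$ over $(a,\fm)=1$ and over the vectors $av$ with $(\gcd v,\fm)=1$. In the terms with $a>Q^{3\theta}$, collect the vectors with a given greatest common divisor $t>Q^{3\theta}$. For each $t$ we get, with a coefficient $O(Q^\epsilon)$, the sum $\cF_{l,l'}$ with $Q/t$ in place of $Q$ inside $\Omega$, and with $(mm',t)=1$. By Cauchy's inequality and \eqref{Gl}, these terms contribute
\[
\ll Q^\epsilon\sum_{t>Q^{3\theta}}(Q/t)^2\cN\ll Q^{2-3\theta+\epsilon}\cN .
\]

Now fix $a\le Q^{3\theta}$. We have $\xi/h,\,\xi'/h\ll Q^{2\theta}$. By Mellin inversion in $|\xi|$ and $|\xi'|$ we may, at a cost $Q^{O(\theta)}$, replace $\Omega_{\xi,\xi'}$ by a bump $\Omega^\sharp$ independent of $\xi,\xi'$. The weights $w,w'$ remain admissible. The exponential in $\Omega_{\xi,\xi'}$ is constant on rays, so \eqref{radial} gives $\iint\Omega^\sharp=0$. We may thus apply Lemma \ref{poisson} to $\Phi(v)=\Omega^\sharp(aq/Q,aq'/Q)$.

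For a dual vector $v$ we write $v=(j,d)$ and $v\sigma=(j',d')$. The map $(q,d)\mapsto(q,q')$ has determinant $h$, so
\[
\widehat\Phi_\nu(v)=\frac{Q^2}{a^2|h|}\Big(\frac{a|h|}Q\Big)^{\nu}\omega_\nu(j,j').
\]
Here $\omega_\nu$ is smooth on $\R^2\setminus\{0\}$, homogeneous of degree $-\nu$, independent of $\sigma$, and rapidly decaying in $\im\nu$. This decay absorbs the polynomial dependence on $\nu$ of all that follows.

Split the dual sum smoothly into blocks $|j|\asymp R_1$, $|j'|\asymp R_2$, and put $R=\max(R_1,R_2)$ and $T=R/\min(R_1,R_2)$. The vectors with $jj'=0$ form one more block, for which $R=|h|$. Let $V(j,j')$ be $R^\nu\omega_\nu(j,j')$ times the cutoff of a block, and let
\[
\cB=(MM')^{1-\nu}\sum_\sigma\sum_{v\ \mathrm{primitive}}V(j,j')\sum_{\substack{m,\bn,m',\bn'\\ (m,al)=(m',al')=1}}w\,\overline{w'}\ e\Big(-\frac{\xi u+\xi'u'}h\Big)(\cI_\nu\varphi)(v).
\]
We write $X\lesssim Y$ for $X\ll Q^{O(\theta)}R^\epsilon Y$.

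\begin{lem}\label{block}
For $3/2\le\re\nu\le3$ we have $\cB\lesssim R^2Q^2$. If $R\ge JQ^{-\kappa}$, then $\cB\lesssim R^2Q^{2-\kappa/2}$.
\end{lem}

This lemma implies \eqref{goal2}. Indeed, $|h|MM'=\cN Q^{O(\theta)}$, so a block contributes
\[
\lesssim Q^2\cN^{-1}(J/R)^{\re\nu}\,|\cB| .
\]
Each block is a finite sum, so we may move its contour freely in $\re\nu>1$. Take $\re\nu=3/2$ if $R<JQ^{-\kappa}$, and $\re\nu=2+2\epsilon$ otherwise. Since $Q^4J^2/\cN=Q^2\cN$, the sum over all blocks and all $a$ is $O(Q^{2-\kappa/2+O(\theta)}\cN)$.

\subsection{Shape of the Dual Sum}
We now express $\cB$ through the sums \eqref{Hdef}. Let $\cP$ be the set of primes dividing $ll'\gcd(m,m')$, and let $g,g'$ be the $\cP$-parts of $m,m'$. Then $g$ and $g'$ have the same prime factors apart from those of $ll'$, and they determine $\cP$. By Rankin's trick,
\begin{equation}\label{rankin}
\sum_{g,g'}(gg')^{-1/2}\ll Q^\epsilon,\qquad \sum_{g,g'}\big(g'\gcd(g,g')\big)^{-1/2}\ll Q^\epsilon .
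\end{equation}
Fix $g$ and $g'$, and put $\fk=gg'(ll')^2$.

\emph{Primes outside $\cP$.} Let $p\mid m$ and $p\notin\cP$, so that $\varphi_p=\psi_p$. If $|\xi|_p=p^i>1$, then $\psi_p$ lies in the image of $E_i-E_{i-1}$. Otherwise $\psi_p=\one_{\Z_p}$. With $z=d/j$, a direct computation gives
\[
(\cI_{p,\nu}\psi_p)(z)=|m|_p^{1-\nu}\,\beta_p\times\begin{cases}e_p(-\xi z),&p\nmid j,\\ 1,&p\mid j,\end{cases}
\]
where
\[
\beta_p=\begin{cases}\one_{p\nmid j}\,(1-p^{-\nu})\,|b|_p^{\nu-1},&\xi\notin\Z_p,\\
(1-p^{-1})\,|m|_p^{\nu-1},&\xi\in\Z_p,\ p\nmid j,\\
(1-p^{\nu-1})\,|m|_p^{\nu-1},&\xi\in\Z_p,\ p\mid j.\end{cases}
\]
Put $\beta_p=1$ for $p\nmid m$. Then $|\beta_p|\le2$ always, and $\beta_p=1-p^{-\nu}$ if $p\mid m$ and $p\nmid bj$. Hence
\begin{equation}\label{f12}
\prod_{p\notin\cP,\ p\nmid j}\beta_p=\sum_{f_1,f_2}\ \prod_{p\mid f_1}(\beta_p-1)\one_{p\mid (b,m)}\prod_{p\mid f_2}(-p^{-\nu})\one_{p\mid m,\ p\nmid b},
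\end{equation}
where $f_1f_2$ is squarefree and prime to $j\fk$. The primes dividing $m'/g'$ are treated in the same way, with $v\sigma$ in place of $v$. Having factored these terms, we detect $(m/g,m'/g')=1$ by a sum of $\mu(f)$ over common divisors $f$. We absorb $(m/M)^{\nu-1}$ into $w$, and similarly for $w'$.

\emph{Primes in $\cP$.} The function $\varphi_\cP=\prod_{p\in\cP}\varphi_p$ is defined modulo $[g,g'](ll')^2$. Therefore
\[
(gg')^{1-\nu}\prod_{p\in\cP}(\cI_{p,\nu}\varphi_p)(v)=\sum_{\iota\mid\fk}c_\iota\int_{\rho\equiv v\,(\mathrm{mod}\,\iota)}\varphi_\cP(\rho)\,d\rho,\qquad \sum_\iota|c_\iota|\lesssim\gcd(g,g')^{-1/2}.
\]
Here $\rho\in\prod_{p\in\cP}\PP^1(\Q_p)$, each integral is a mean value, and the $c_\iota$ do not depend on $\xi,\xi',\sigma$ or $v$. Expand the factors at $p\mid l$ by \eqref{three}. The $\cP$-component of $\psi^{(l)}(\rho)$ becomes a sum of $O(Q^\epsilon)$ terms. Each is the product of a condition on $\rho$, a bounded function of the $\cP$-part of $b$, and $e_\cP(-\xi\rho^*)$, where
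\[
\rho_p^*=\rho_p\in\Z_p\ \ (p\mid g),\qquad \rho^*_p\in\{0,\rho_p\}\cap p^{-1}\Z_p\ \ (p\mid l),\qquad \rho_p^*=0\ \ (p\nmid gl).
\]

\emph{Reassembling.} Suppose $jj'\neq0$. By \eqref{zz} and $e(\xi z)=\prod_pe_p(\xi z)$,
\[
e\Big(-\frac{\xi u}h\Big)\prod_{p\notin\cP,\ p\nmid j}e_p(-\xi z)=e\Big(-\frac{\xi j'}{hj}\Big)\prod_{p\mid j\fk}e_p(\xi z).
\]
Fix $\varpi=(g,g',f,f_1,f_2,f_1',f_2')$, $\iota$, $\sigma$, $v$, $\rho$ and the terms chosen in \eqref{three}. The sum over $m,\bn,m',\bn'$ now factors as $\cH(y,\vartheta)\overline{\cH'(y',\vartheta')}$, times a coefficient of size $\lesssim(f_2f_2')^{-3/2}$. The first factor is a sum \eqref{Hdef} with $\cS$ the set of primes dividing $j\fk aff_1f_2$, and
\[
d_1=f_1,\qquad d_2=g[f,f_1],\qquad \vartheta=-\frac{Bj'}{Mhj},\qquad
y_p=\begin{cases}z-\rho^*_p,&p\in\cP,\\ z,&p\mid j,\ p\notin\cP,\\ 0,&\text{otherwise}.\end{cases}
\]
Its coefficient $c(b,m)$ depends on $j$, but not on $d$ or $\rho$. The second factor is similar, with $\vartheta'=Bj/(M'hj')$.

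\subsection{Proof of Lemma \ref{block}}
\emph{Step 1: mean squares.} Fix $j\ne0$, and let $d$ modulo $j$ and $\rho$ vary. We claim that the distribution of $y$ is at most $l$ times a $\cU$-invariant probability measure. To see this, consider each prime.
\begin{itemize}
\item If $p\mid g$ and $p\nmid j$, then $y_p$ is uniformly distributed in $\iota\Z_p$.
\item If $p\mid g$ and $p\mid j$, the integrand vanishes unless $p\nmid\iota$, and then $y_p$ is uniformly distributed in $z+\Z_p$.
\item At the other primes dividing $j\fk$ we have $\xi\in\Z_p$, so only $y_p$ modulo $\Z_p$ matters. It equals $z$ or, if $p\mid l$, one of the $p$ classes in $z+p^{-1}\Z_p$.
\end{itemize}
Since $(z\bmod\Z_p)_{p\mid j}$ runs through a $\cU$-orbit, the claim follows. So Lemma \ref{lemB} bounds the mean squares of $\cH^0$ and $\cH^1$ over $d$ and $\rho$.

By symmetry suppose $R_1\le R_2$, so that $\vartheta\lesssim T$ and $\vartheta'\lesssim1$. Each pair $(j,d\bmod j)$ comes from $O(T)$ pairs $(\sigma,v)$ in the block, and each $(j',d'\bmod j')$ comes from $O(1)$. Since $PM\lesssim Q$, Cauchy's inequality gives
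\begin{equation}\label{cauchy}
\sum_{\sigma,v}\int|\cH\,\cH'|\,d\rho\ \lesssim\ T^{\frac12}R_1R_2\Big\{\Big(\frac{T\cN}{d_1d_2}\Big)^{\frac12}+\frac Q{d_2}\Big\}\Big\{\Big(\frac{\cN}{d_1'd_2'}\Big)^{\frac12}+\frac Q{d_2'}\Big\}.
\end{equation}
The term $Q/d_2$ is absent if $\cH$ is replaced by $\cH^1$, and likewise for $\cH'$. All parameters in $\varpi$ are $O(Q^2)$. The sums of $(d_1d_2)^{-1/2}$ and of $d_2^{-1}$ over $f_1$ are $O(Q^\epsilon(gf)^{-1/2})$. By \eqref{rankin}, summing over $\varpi$ and $\iota$ therefore costs only $Q^{O(\theta)}$. With \eqref{sizes} we obtain
\begin{equation}\label{step1}
\cB\lesssim R^2Q^2\big(Q^{-c/4}+T^{-1/2}\big),\qquad \cB-\cB^0\lesssim R^2Q^{2-c/4},
\end{equation}
where $\cB^0$ is the part of $\cB$ in which both $\cH$ and $\cH'$ are replaced by their means $\cH^0$ and $\cH'^{\,0}$.

\emph{Step 2: the block $jj'=0$.} Say $j=0$. Then $v=(0,\pm1)$ and $v\sigma=\pm(h,u')$, and $u'$ runs through the invertible classes modulo $h$. Every prime divides $j$, so the $\beta_p$ force $m/g$ to divide $b$. Hence the sum over $m,\bn$ is $O(Q^\epsilon B/f)$. By Step 1, the sum over $m',\bn'$ is $\lesssim Q(g'f)^{-1/2}$ on average over $\sigma$ and $\rho$. The second bound in \eqref{rankin} now gives $\cB\lesssim|h|BQ\lesssim R^2Q^2/N_1$, which suffices.

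In view of \eqref{step1}, it remains to bound $\cB^0$ when
\begin{equation}\label{range}
T\le Q^\kappa\quad\text{and}\quad R\ge JQ^{-\kappa},\qquad\text{so that}\quad \cN^2\le R^2Q^{2+2\kappa}.
\end{equation}

\emph{Step 3: large parameters.} The mean of $e_p(xt)$ over $x\in\Z_p^\times$ is $1$, $-1/(p-1)$ or $0$, according as $|t|_p\le1$, $|t|_p=p$ or $|t|_p>p$. For $p\mid j$ we have $|y_p|_p=|j|_p^{-1}$, unless $p\mid l$ and $p\,\|\,j$. So the mean of $e_\cS(\xi xy)$ over $\cU$ is $\lesssim(b,j)/|j|$. As $(f_1,j)=1$, summing trivially gives
\[
\cH^0\lesssim\frac{\cN}{|j|\,d_1d_2}.
\]
The block has $O(R_1R_2)$ pairs $(\sigma,v)$. So a given $\varpi$ contributes to $\cB^0$ an amount
\[
\lesssim\ \cN^2\,\big(gg'f_1f_1'[f,f_1][f,f_1']\big)^{-1}(f_2f_2')^{-3/2}.
\]
Let $|\varpi|$ be the product of the seven parameters. Since $[f,f_1]\ge f^{2/3}f_1^{1/3}$, the sum of this bound over $\varpi$ is still $\lesssim\cN^2$ after inserting $|\varpi|^{1/4}$. By \eqref{range}, the terms with $|\varpi|>Q^{12\kappa}$ contribute $\lesssim R^2Q^{2-\kappa}$.

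Next put $g_0=(j,h)=(j',h)$. Only $O(R_1R_2/g_0)$ pairs $(\sigma,v)$ have a given value of $g_0$. So the terms with $g_0>Q^{3\kappa}$ also contribute $\lesssim R^2Q^{2-\kappa}$.

\emph{Step 4: cancellation in the dual modulus.} Now let $|\varpi|\le Q^{12\kappa}$ and $g_0\le Q^{3\kappa}$. Open $\cH^0$ and $\cH'^{\,0}$. Fix $\varpi$, $\iota$, $j'$, $m'$, $\bn'$, $m$ and the sign of $j$. Put
\[
K=|h|\,g_0\,\fk\le\Lambda Q^{O(\kappa)},\qquad \fq=K\,a\,m\,|j'|\,|\varpi| .
\]
Fix also the parts $j_0$ of $|j|$ and $b_0$ of $b$ that are composed of primes dividing $\fq$, and write $|j|=j_0j_1$. There are $O((QR)^\epsilon)$ choices of $j_0,b_0$. We shall find cancellation in the sum over $j_1$ and $\bn$.

The local factors at the primes $p\nmid\fq$ multiply to $c_{j_1}(b)/\phi(j_1)$. Those at the primes $p\mid\fq$ outside $\cP$ are now constant.

For given $\sigma$, the mean over $\rho$ of the factors at $\cP$ depends only on $v$ modulo $\fk$. Indeed, the domain of $\rho$ depends only on $v$ modulo $\iota$. If $p\nmid j$, then $\xi z$ modulo $\Z_p$ is determined by $v$ modulo $\fk$. If $p\mid j$, then $|z-\rho_p^*|_p=|j_0|_p^{-1}$, except when $p\mid l$ and $p\,\|\,j$. In that case $\xi\in\Z_p$, and $z$ modulo $\Z_p$ is determined by $v$ modulo $p^2$. The same applies to $v\sigma$.

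Given $j$ and $j'$, the pairs $(\sigma,v)$ correspond to the classes $u$ with $ju\equiv j'\pmod h$ for which $d=(j'-ju)/h$ is prime to $j$. There are at most $g_0$ such classes. At a prime $p\nmid h$ the coprimality says that $p\nmid(j,j')$, which is decided by $j_0$. At the primes dividing $h$ it depends only on $j$ modulo $hg_0$. Finally, $v$ modulo $\fk$ depends only on $j$ modulo $h\fk$. So the sum over $(\sigma,v)$ and $\rho$ produces a function $F(j_1)\ll g_0Q^\epsilon$ of period $K$.

The archimedean factors are smooth functions of $j$ and $b$. Since $T\le Q^\kappa$, we can separate these two variables at a cost $Q^{O(\kappa)}$, keeping the factor $\cV(D_\bn)$. The three largest scales in $\bn$ are $N_2=P$, $N_3$ and $N_4$. By Lemma \ref{lemC} and \eqref{sizes}, the sum over $j_1$ and $\bn$ is
\[
\lesssim Q^{O(\kappa)}B\Big\{\Big(\frac{\Lambda P}B\Big)^{\frac12}+N_4^{-\frac12}\Big\}\ll BQ^{-c/4+O(\kappa)}.
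\]
Let $j''$ be the largest divisor of $j'$ prime to $\fk$. The constant factors include those of $\cH'^{\,0}$ at the primes dividing $j''$, whose product is $\lesssim(b',j'')/j''$. The sum of this over $j',m',\bn'$ is $\lesssim\cN$. Summing also over $m$ and $\varpi$, the terms of this step contribute
\[
\lesssim\cN^2Q^{-c/4+O(\kappa)}\le R^2Q^{2-c/4+O(\kappa)}.
\]
For small $\kappa$ this proves Lemma \ref{block}, and with it Proposition \ref{key}. \qed

\section{Proof of Theorem \ref{main}}

Put $c=1/(20r)$. Let $\theta$ be small enough for the proof of Proposition \ref{key} for all $4\le s\le r$, and let $0<\eta\le c\theta/20$ be small in terms of $c$. We allow $|\re\alpha_i|\le2/\log Q$ and $|\im\alpha_i|\le2$.

\subsection{Dissection of the Moment}
For a weight $W(q,\bn)$ with $\bn=(n_1,\dots,n_r)$, put
\[
\fS(W)=\sum_q\ \sumb_{\chi\,(\mathrm{mod}\,q)}\Big(\frac{\tau(\overline\chi)}{\sqrt q}\Big)^{\ell}\ \sum_\bn\chi([\bn])\,W(q,\bn).
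\]
Apply the functional equation $L(\frac12-z,\overline\chi)=q^{-1/2}\tau(\overline\chi)\gamma_q(z)L(\frac12+z,\chi)$ to the $\ell$ factors of $\cM(\alpha)$ indexed by $S_0$. Fix a smooth $U$ supported in $[\frac12,2]$ with $\sum_{N\in2^\Z}U(x/N)=1$. For $\bN\in(2^\Z)^r$ let
\[
W_\bN(q,\bn)=\Psi\Big(\frac qQ\Big)\int_\R H(t)\prod_{j\in S_0}\gamma_q(\alpha_j+it)\prod_{i=1}^rn_i^{-\frac12-\alpha_i-it}\,U\Big(\frac{n_i}{N_i}\Big)\,dt .
\]
The operator $\cD=\cD(D_\bn)$ multiplies $\prod n_i^{-1/2-\alpha_i-it}$ by $\cD(\alpha)$. Hence
\begin{equation}\label{dissect}
\cD(\alpha)\,\cM(\alpha)=\sum_\bN\fS(\cD W_\bN).
\end{equation}
By Poisson summation in the longest variable, the series converges, and the terms with $\max N_i>Q^{1+\eta}$ are negligible.

Write $\Pi=N_1\cdots N_r$. Moving the $t$-contour to $\im t=\pm1/5$ shows that $W_\bN$ is
\begin{equation}\label{size}
\Pi^{-1/2}\min\big(\Pi/Q^\ell,\,Q^\ell/\Pi\big)^{1/5}
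\end{equation}
times a bump at scale $(Q,\bN)$. By Theorem \ref{lind}, $\fS(W)\ll\Pi^{1/2}Q^{2+\epsilon}$ for any such bump $W$. Call $\bN$ \emph{relevant} if
\[
1\le N_i\le Q^{1+\eta}\quad\text{for all }i,\qquad Q^{\ell-\eta}\le\Pi\le Q^{\ell+\eta}.
\]
The other $\bN$ contribute $O(Q^{2-\eta/5+\epsilon})$ to \eqref{dissect}.

\subsection{The Diagonal Main Terms}
Let $|S|=\ell$. Poisson summation in the variables indexed by $S$ gives
\begin{equation}\label{flipS}
\fS(W)=\sum_qq^{-\ell/2}\sumb_{\chi\,(\mathrm{mod}\,q)}\ \sum_{\substack{m_j\ge1\ (j\in S)\\ n_i\ge1\ (i\notin S)}}\chi(n)\overline\chi(m)\,W^S,\qquad
W^S=\int W\prod_{j\in S}2\cos\Big(\frac{2\pi m_jn_j}q\Big)dn_j,
\end{equation}
where $m=\prod_{j\in S}m_j$ and $n=\prod_{i\notin S}n_i$. Let $\fD_S(W)$ be the contribution of the terms $m=n$.

\begin{prop}\label{diag}
We have $\sum_\bN\fD_S(\cD W_\bN)=\cD(\alpha)\cR_S(\alpha)$, and
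\begin{equation}\label{diagbd}
\fD_S(\cD W_\bN)\ll Q^{2+\epsilon}\Big\{\min\Big(\frac\Pi{Q^\ell},\frac{Q^\ell}\Pi\Big)\prod_{i\notin S}\min\Big(N_i,\frac1{N_i}\Big)\prod_{j\in S}\min\Big(\frac{N_j}Q,\frac Q{N_j}\Big)\Big\}^{1/5}.
\end{equation}
\end{prop}

\begin{proof}
For $0<\re u<1$ we have $q^{-1/2}\int_0^\infty x^{-u}\,2\cos(2\pi mx/q)\,dx=\gamma_q(u-\frac12)^{-1}m^{u-1}$. So Mellin inversion in $\bn$ gives
\[
\fD_S(\cD W_\bN)=\sum_q\phi^\flat(q)\int\widetilde{W_\bN}(q,u)\ \frac{\cD(u)\,Z_{S,q}(u-\frac12)}{\prod_{j\in S}\gamma_q(u_j-\frac12)}\ \frac{du}{(2\pi i)^r},
\]
initially with $\re u_i=\frac7{10}$ for $i\notin S$ and $\re u_j=\frac3{10}$ for $j\in S$. The factor $\cD(u)$ cancels the poles in \eqref{Zdef}. We may therefore move each line to either of $\re u_i=\frac12\pm\frac15$. With \eqref{size} this gives \eqref{diagbd}.

If $F$ is holomorphic and of polynomial growth in a vertical strip around $s$, then
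\[
\sum_{N\in2^\Z}\int\widetilde U(u-s)N^{u-s}F(u)\,\frac{du}{2\pi i}=F(s).
\]
To see this, sum over $N<1$ on a line to the right of $s$ and over $N\ge1$ on a line to the left. The result is the sum of the residues of $\widetilde U(z)F(s+z)/(2^z-1)$, and $\widetilde U$ equals $\log2$ at $0$ and vanishes at the other zeros of $2^z-1$. Apply this in each variable, with $s=\frac12+\alpha_i+it$. Since $\cD$ and $Z_{S,q}$ are invariant under a common translation, the first assertion follows.
\end{proof}

\subsection{The Off-diagonal Terms: Short Sums}\label{secASL}

\begin{prop}\label{short}
Let $\bN$ be relevant, and let $W=\cD W_0$ for a bump $W_0$ at scale $(Q,\bN)$. Suppose that $N_j\ge Q^c$ for $j\in S$, and that $\prod_{i\notin S}N_i\le Q^{2-c}$. Then $\fS(W)=\fD_S(W)+O(\Pi^{1/2}Q^{2-c/3})$.
\end{prop}

\begin{proof}
Put $X=Q^{2\eta}\prod_{i\notin S}N_i$ and $P=Q^{1-c+\epsilon}$. In \eqref{flipS} the operator $D_{n_j}$ becomes $-1-D_{m_j}$. Split $W_0^S$ dyadically in the $m_j$ before applying the differential operator. Up to a negligible error we have $m_j\le Q^{1+\epsilon}/N_j\le P$, and so $m,n\ll X$. Each piece of $q^{-\ell/2}W^S$ is $O(\Pi^{1/2}Q^{O(\eta)}/X)$ times a weight $w$, which is $\cV((D_{m_j})_{j\in S})$ applied to a bump. By orthogonality, the terms $m\ne n$ of such a piece give
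\[
\mathcal O=\frac12\sum_\pm\sum_{a,d}\mu(a)\phi(d)\sum_{\substack{m\neq n,\ d\mid m\pm n\\ (mn,\,ad)=1}}w(ad,\dots).
\]
Here and below, the sums over $m$ and $n$ run over all the $m_j$ and $n_i$. It suffices to show that $\mathcal O\ll XQ^{2-c/2+O(\eta)}$. Let $E=Q^{c/2}$. We suppress factors $Q^\epsilon$.

We use Lemma \ref{lemA} in the following form, obtained by fixing the parts of $m$ and $n$ supported on the primes of $ag$ and of the modulus of $\chi$. Consider the sum with the factor $\overline\chi(m/g)\chi(n/g)m^{it}n^{it'}$, over $g\mid(m,n)$ and $(mn,a)=1$. It is $O(X/g)$ if $\chi$ is non-principal. If $\chi$ is principal it is $O((X^{1/2}+P)X/g)$, where we have summed trivially over $n$.

For $a>E$, restore the terms $m=n$ at a cost $XQ^2/E$, and detect the congruence by characters modulo $d$. These terms contribute $\ll XQ^2/E+QX(X^{1/2}+P)$.

For $a\le E$ we have $d>2$, so the terms with $m=n$ and the sign $+$ do not occur anyway. Given $d\mid m\pm n$, the coprimality condition says that $(mn,a)=1$ and $(n,d)=1$. Write
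\[
\one_{(n,d)=1}\,\phi(d)=d\sum_{f\mid(n,d)}\ \sum_{f'\mid d}\frac{\mu(f)\mu(f')}{f'},
\]
and replace $d$ by the complementary divisor $h=|m\pm n|/d$, so that $1\le h\ll aX/Q$. The conditions become $f\mid n$ and $\fq\mid m\pm n$, where $\fq=[f,f']h$.

The weight now contains $Q/a$ times a bump in $a|m\pm n|/(hQ)$. As a function of $\log(m/n)$ and $\log n$, this bump has some width $\Delta\ll1$ in the first variable and is smooth on that scale, and it is smooth on the scale $1$ in the second. Its Fourier transform therefore has $L^1$-norm $O(1)$, and decays rapidly beyond a fixed power of $Q$. So we may replace it by $m^{it}n^{it'}$.

Put $g=(n,\fq)$, which is a multiple of $f$, and use characters modulo $\fq/g$. The sum over $m,n$ is $\ll X/f+X(X^{1/2}+P)/\fq$. Summing over $a\le E$, $h$ and $f,f'\ll Q$ with the weight $Q/(af')$ gives $X^2E+QX(X^{1/2}+P)$. Altogether
\[
\mathcal O\ll X\big(Q^2/E+XE+QX^{1/2}+QP\big)\ll XQ^{2-c/2+O(\eta)}.\qedhere
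\]
\end{proof}

\subsection{The Off-diagonal Terms: Long Sums}

\begin{prop}\label{long}
Let $\ell=3$, let $\bN$ be relevant with $N_1\ge\dots\ge N_r$, and let $W=\cD W_0$ for a bump $W_0$ at scale $(Q,\bN)$. If $N_1N_2N_3<Q^{1+2c}$, then $\fS(W)\ll\Pi^{1/2}Q^{2-\eta}$.
\end{prop}

\begin{proof}
Since $\Pi\ge Q^{3-\eta}$, we have $N_4\ge Q^{1/r}=Q^{20c}$. Let $s\ge4$ be minimal with $C=N_1\cdots N_s\ge Q^{1+2c}$. Then $Q^{2c}\le\Lambda=C/Q\le Q^{2c}N_4$, so \eqref{hyp} holds. Put $A=\Pi/C$.

Separate $n_{s+1},\dots,n_r$ from the other variables of $W_0$, and glue them, together with a sign, into one variable $a$. From now on $\bn=(n_1,\dots,n_s)$. The polynomial $\cD$ in $s$ variables divides the one in $r$ variables. So by \eqref{open} it suffices to bound
\[
\Sigma=Q^{-1/2}\sum_{|a|\asymp A}\beta_a\sum_q\ \sums_{x\,(\mathrm{mod}\,q)}e\Big(\frac{ax}q\Big)\sum_\bn W_1(q,\bn)\,\Kl_2(\overline x\,[\bn];q),
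\]
where $\beta_a\ll Q^\epsilon$ and $W_1$ is $\cD(D_\bn)$ applied to a bump.

Majorize the range of $a$ by $\omega(a/A)$, where $\omega\ge0$ is an even Schwartz function whose Fourier transform has compact support. Cauchy's inequality and Poisson summation in $a$ give
\[
|\Sigma|^2\ll Q^{-1+\epsilon}A^2\sum_{|h|\ll Q^2/A}|\cT_h(W_{2,h})|,\qquad W_{2,h}=W_1(q,\bn)\,\overline{W_1(q',\bn')}\ \widehat\omega\Big(\frac{Ah}{qq'}\Big).
\]
Here $Q^2/A\le\Lambda Q^\eta$. Use \eqref{edge} for $|h|<\Lambda Q^{-c\theta}$, and Corollary \ref{keycor} for the other $h$. Since $A^2\Lambda C=\Pi^2/Q$ and $\eta\le c\theta/20$, we obtain
\[
|\Sigma|^2\ll\Pi^2Q^{1+\epsilon}\big(Q^{-c\theta}+Q^{\eta-c\theta/3}\big)\ll\Pi\,Q^{4-2\eta}.\qedhere
\]
\end{proof}

\subsection{Concluding Theorem \ref{main}}
We claim that every relevant $\bN$ satisfies
\begin{equation}\label{each}
\fS(\cD W_\bN)=\sum_{|S|=\ell}\fD_S(\cD W_\bN)+O(Q^{2-\eta}).
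\end{equation}
Relabel so that $N_1\ge\dots\ge N_r$, and let $S_1=\{1,\dots,\ell\}$. If $S\neq S_1$, there are $j\in S$ and $i\notin S$ with $N_j\le N_i$, and \eqref{diagbd} gives $\fD_S\ll Q^{9/5+\epsilon}$. Relevance implies $N_\ell\ge Q^{(1-3\eta)/r}\ge Q^{2c}$. If $\ell\le2$, or if $\ell=3$ and $N_1N_2N_3\ge Q^{1+2c}$, then Proposition \ref{short} applies to $S_1$. Otherwise Proposition \ref{long} applies, and $\fD_{S_1}\ll Q^{9/5}$ by \eqref{diagbd}. Together with \eqref{size}, this proves \eqref{each}.

By \eqref{diagbd}, the $\bN$ that are not relevant contribute $O(Q^{2-\eta/5+\epsilon})$ to $\sum_\bN\fD_S(\cD W_\bN)$. Here we use that $\fD_S$ vanishes when $N_i<1$ for some $i\notin S$. There are $O((\log Q)^r)$ relevant $\bN$. So \eqref{dissect}, \eqref{each} and Proposition \ref{diag} give
\[
\cD(\alpha)\,\Delta(\alpha)\ll Q^{2-\eta/6},\qquad\text{where}\quad\Delta(\alpha)=\cM(\alpha)-\sum_{|S|=\ell}\cR_S(\alpha).
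\]

The function $\Delta$ is holomorphic. Indeed, $\sum_SZ_{S,q}(\alpha)\prod_{j\in S}\gamma_q(\alpha_j+it)^{-1}$ is symmetric in $\alpha$. Its product with $\cV(\alpha)$ is holomorphic and antisymmetric, and hence divisible by $\cV(\alpha)$.

Let $\alpha$ be as in the theorem, and put $\alpha(z)=\alpha+z\,(1,2,\dots,r)$. The polynomial $z\mapsto\cD(\alpha(z))$ has leading coefficient at least $1$. By Jensen's formula, the mean of $\log|\cD(\alpha(z))|$ over the circle $|z|=1/(r\log Q)$ is at least $-O(\log\log Q)$. Since $\log|\Delta(\alpha(z))|$ is subharmonic, we get $\Delta(\alpha)\ll Q^{2-\eta/6}(\log Q)^{O(1)}$. This proves Theorem \ref{main} with $\delta=\eta/7$. \qed

\begin{proof}[Proof of Corollary \ref{leading}]
We compute $\sum_S\cR_S(0)$ as the mean value over $\alpha=z(1,\dots,r)$ with $|z|=1/(r\log Q)$. On this circle we may replace $\gamma_q(\alpha_j+it)$ by $q^{\alpha_j}\gamma_q(it)$, each $\zeta(1+x)$ by $1/x$, and $A_{S,q}(\alpha)$ by $A_{S_0,q}(0)$. The total error is $O(Q^2(\log Q)^{k\ell-1+\epsilon})$. We are left with the value at $\alpha=0$ of the entire function
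\[
\sum_{|S|=\ell}\ \prod_{j\in S}q^{-\alpha_j}\prod_{i\notin S,\ j\in S}(\alpha_i-\alpha_j)^{-1}.
\]
This function is the limit, as $n\to\infty$, of $(n^{-1}\log q)^{k\ell}$ times the Schur polynomial of the rectangle $(n^\ell)$ at the points $q^{-\alpha_i/n}$. By Weyl's dimension formula, its value at $0$ is $(\log q)^{k\ell}\prod_{j=0}^{\ell-1}j!/(k+j)!$. Now take $\ell=3$.
\end{proof}

\section{Concluding Remarks}

\subsection{Relation to $GL(3)$}
The following interpretation is heuristic and was not used above. When $q$, $q'$ and $h$ are pairwise coprime, the summand of $\cT_h$ is a product of a Kloosterman sum modulo $q$ twisted by $q'$ and one modulo $q'$ twisted by $q$. This is the shape of the Kloosterman sum for the long Weyl element of $GL(3)$ \cite{BFG}. One therefore expects $\cT_h$ to be a spectral average of products of smooth sums of $GL(3)$ Hecke eigenvalues. A standard $L$-function on $GL(3)$ has at most three poles, and the Vandermonde determinant prevents two variables from using the same pole. This explains why \eqref{hyp} asks for four long variables.

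\subsection{Four Swaps}
The argument does not reach $\ell=4$, and so it says nothing new about the eighth moment. In that case two variables must be dualized before the reciprocity can be applied. The dual sum is then shorter only when their product exceeds $Q$, and this fails in the critical range. We have made no attempt to optimize $\delta$, or to replace Theorem \ref{lind} by mean value estimates.

\end{document}
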